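\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\As}{As}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\GSp}{GSp}\DeclareMathOperator{\GSpin}{GSpin}
\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Conf}{Conf}\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\reg}{reg}
\newcommand{\QQ}{\mathbf{Q}}\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\PP}{\mathbf{P}}\newcommand{\Af}{\mathbf{A}_{\mathrm f}}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cD}{\mathcal{D}}
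\newcommand{\cK}{\mathcal{K}}\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}\newcommand{\mot}{\mathrm{mot}}

\title{Motivic classes for quadratic twists of the adjoint of a modular form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a non-CM newform of weight $k\ge 2$, of any level and character, and let $\chi$ be an even character of order at most two. For odd $m$ with $k\le m\le 7$, we construct a motivic cohomology class on a Hilbert modular surface whose regulator is $L'(\ad f\otimes\chi,1-m)$ times a non-zero rational Betti class, as Beilinson's conjecture predicts. These twists are outside the range of the Beilinson--Flach and Asai--Flach classes.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Setting}

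Let $M$ be the adjoint motive of a newform $f$ of weight $k\ge2$, possibly twisted by a Dirichlet character. According to Beilinson \cite{Be}, the leading term of $L(M,s)$ at $s=1-m$ should be a regulator of classes in the motivic cohomology of $M(m)$. Such classes are also the usual raw material for Euler systems. For instance, Loeffler and Zerbes \cite{LZ} obtain an Euler system for the adjoint by finding it inside the Asai motive of a Hilbert modular surface, where the Asai--Flach classes are available.

Both these classes and the Beilinson--Flach classes are pushed forward from a modular curve. The Clebsch--Gordan rule therefore confines them to the twists $1\le m\le k-1$. The conjecture also predicts classes for every $m\ge k$, and these need a different source.

\subsection{Overview of the results}

We construct classes in the range $m\ge k$, for the twist of the adjoint by any even character $\chi$ with $\chi^2=1$, and we compute their regulators. The result is Theorem \ref{thm:main}. Its proof has three steps.

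First we show that the holomorphic Siegel Eisenstein series of genus two, level one and weight $4$, $6$ or $8$ comes from motivic cohomology. This holds because the relevant part of the motive of $\cA_2$ is mixed Tate, which we prove by exchanging the branch points and the marked points of a hyperelliptic curve.

Next we restrict Hecke translates of this class to Hilbert modular surfaces. Although the class has level one, its translates reach every real quadratic field and every level. Each term of the Eisenstein series restricts to a Thom form of a totally real cycle, and the constant of proportionality is the integral of a polynomial over a $3$-dimensional ball.

Finally, the Hecke operators sum these cycles to the required $L$-value times a single cycle. Since that cycle is rational, no comparison of periods is needed.

The result falls short of the natural goal, which is to treat every odd $m\ge k$. We reach only $m\le7$, and hence only $k\le 7$. For $m=9$ the Igusa cusp form of weight $10$ appears, and the motive in the first step is no longer mixed Tate. We also prove only the existence part of the conjecture, using open Shimura varieties. We make no claim about integrality, or about the rank of motivic cohomology.

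\subsection{Relation to other work}

The idea of pulling back a Siegel Eisenstein class to study the adjoint belongs to Sangiovanni Vincentelli and Skinner. They have announced an Euler system obtained in this way from \'etale cohomology (see \cite[\S1.3]{LZ}). We do not use their results. The underlying integral is that of the doubling method of Garrett and B\"ocherer, or of its orthogonal version due to Murase and Sugano. Our use of Thom forms follows Kudla and Millson.

For regulator formulae in the range $m\le k-1$ see \cite{Be,Ki,KLZ}. Forms with complex multiplication are covered at all twists by Deninger \cite{De}. The exchange of points in \S\ref{ss:recip} is a motivic version of a familiar use of quadratic reciprocity over finite fields, as in \cite{DP}. Related point counts are in \cite{Bg}, and Canning and Larson \cite{CL} study the Chow rings of moduli of pointed curves by other means.

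\section{Statement of the theorem}

\subsection{Adjoint $L$-functions}

Fix a newform $f$ of weight $k\ge2$ without complex multiplication, and let $\tau$ be the unitary automorphic representation it generates. Let $F$ be a real quadratic field of discriminant $D$ and character $\chi$. We also allow $F=\QQ\times\QQ$, with $D=1$ and $\chi=1$. Put
\[ L(s)=L(s,\ad\tau\otimes\chi). \]
At a good prime $p$ the Euler factor is the inverse of
\begin{equation}\label{eq:euler}
 (1-\alpha_pp^{-s})(1-\chi(p)p^{-s})(1-\alpha_p^{-1}p^{-s}),\qquad |\alpha_p|=1.
\end{equation}
Let $E\subset\RR$ be the number field generated by the coefficients of $L(s)$. Using all the conjugates of $f$, we regard $L(s)$ as taking values in $E\otimes\CC$.

\begin{lemma}\label{lem:fe}
Let $m\ge k$ be odd. Then $L(s)$ has a simple zero at $s=1-m$, and
\[ L'(1-m)\in\QQ^\times\cdot\pi^{1-3m}D^{-1/2}L(m). \]
\end{lemma}

\begin{proof}
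By \cite{GJ} there is a functional equation under $s\mapsto1-s$, with gamma factor $\Gamma_\RR(s+1)\Gamma_\CC(s+k-1)$. Its sign is $+1$, since the representation is orthogonal \cite[Theorem 1.5.3]{Ar}. Up to $\QQ^\times$, the gamma factor has value $\pi^{-(m+1)/2-(m+k-1)}$ at $s=m$. At $s=1-m$ it has a simple pole with residue $\pi^{(m-1)/2+m-k}$.

It remains to see that the conductor is $D$ times a square. At a prime where $\tau$ is a principal series or a twist of Steinberg this is immediate. At a supercuspidal prime the parameter is a real representation with finite image and determinant $\chi$. Its conductor exponent then has the parity of that of $\chi$, by \cite{Se}.
\end{proof}

\subsection{Shimura varieties}

Let $V=\QQ\ell_0\oplus W_0\oplus\QQ\ell_0'$. Here $\ell_0,\ell_0'$ are null vectors with $(\ell_0,\ell_0')=1$, and their orthogonal complement $W_0$ has Gram matrix $\mathrm{diag}(1,1,-1)$. Then $G=\GSpin(V)$ is $\GSp_4$. Put
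\[ e=\tfrac12\ell_0+D\ell_0',\qquad v_0=\tfrac12\ell_0-D\ell_0',\qquad V'=e^\perp=\QQ v_0\oplus W_0, \]
so that $(e,e)=D$ and $(v_0,v_0)=-D$. The even Clifford algebra of $V'$ is $M_2(\QQ)\otimes F$. This identifies
\[ H=\GSpin(V')=\{h\in\operatorname{Res}_{F/\QQ}\GL_2:\det h\in\mathbf{G}_m\}, \]
and the stabiliser of $v_0$ becomes the diagonal $\GL_2$.

Let $\cD$ be the space of null lines $\CC X\subset V_\CC$ with $(X,\bar X)<0$, or equivalently of oriented negative planes in $V_\RR$. Let $\cD'\subset\cD$ be the locus $(X,e)=0$. The Shimura varieties of $(G,\cD)$ are the Siegel threefolds, and the one of level $G(\hat\ZZ)$ is the stack $\cA_2$. Its cohomology is understood as the invariants in the cohomology of a Galois cover. The Shimura varieties $Y_K$ of $(H,\cD')$, for neat $K\subset H(\Af)$, are Hilbert modular surfaces over $\QQ$. For $D=1$ their components are products of two modular curves.

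Write $\Sym^a_0$ for traceless symmetric tensors. Ancona's functor \cite{An} turns $\Sym^a_0V$ and $\Sym^j_0V'$ into relative Chow motives $\cV_a$ and $\cW_j$ of weight zero. It is compatible with Hecke translation and with restriction from $G$ to $H$ \cite{To}. The motive $\cV_1$ is the primitive part of $R^2\QQ(1)$ of the universal abelian surface, and $X$ spans the top step of its Hodge filtration.

Fix a $G(\hat\ZZ)$-stable lattice $\Lambda\subset V$. Throughout, $S$ is a finite set of primes containing those which divide $2D$ or the level of $f$. We take it so large that, for $p\notin S$, the lattice $\Lambda_p$ is self-dual and contains $e$ and $v_0$. For such $p$ put $\Lambda_p'=\Lambda_p\cap V'_{\QQ_p}$ and $K_p=\GSpin(\Lambda'_p)$. We only use levels $K=K_S\prod_{p\notin S}K_p$. Let $T_p$ be the Hecke operator which sums over the neighbours of $\Lambda_p'$, that is, the self-dual lattices meeting it with index $p$.

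\subsection{The motive}\label{ss:motive}

Let $\omega_\tau$ be the central character of $\tau$. If $F$ is a field, choose a finite order Hecke character $\psi$ of $F$ whose restriction to $\QQ$ is $\omega_\tau^{-1}\chi$. This is possible because $F$ is totally real. Let $\Pi$ be the base change of $\tau$ twisted by $\psi$. If $D=1$, let $\Pi=\tau\boxtimes\tau^\vee$. In both cases $\Pi$ is cuspidal, its central character is trivial on the ideles of $\QQ$, and
\begin{equation}\label{eq:asai}
 L^S(s,\Pi,\As)=\zeta^S(s)L^S(s),
\end{equation}
where we have enlarged $S$ to contain the primes at which $\Pi$ ramifies. On the spherical vector of $\Pi_p$, the operator $T_p$ acts by $p$ times the trace of the Asai parameter, namely
\[ t_p=p\,(1+\chi(p)+\alpha_p+\alpha_p^{-1})\in E. \]

From now on $j=k-2$. Let $N_K$ be the largest quotient of $H^2(Y_K(\CC),\cW_j(1))\otimes E$ on which $T_p=t_p$ for all $p\notin S$. By \cite{BL}, its $\ell$-adic realisations are, up to semisimplification, sums of copies of $1\oplus(\ad\rho_f\otimes\chi)$. The trivial summand is the one associated with Hirzebruch--Zagier cycles \cite{HLR}. We write $M_K$ for the quotient of $N_K$ by the classes of these cycles, taken with coefficients. It is our realisation of the twisted adjoint, with some multiplicity. The only property of the cycle classes that we use is that they have Hodge type $(0,0)$.

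\subsection{The main theorem}

For $m\ge k$ the step $F^{m+1}$ of the Hodge filtration vanishes on $H^*(Y_K,\cW_j)$. The real Deligne cohomology of $\cW_j(m+1)$ over $\CC$, in degree $3$, is therefore $H^2(Y_K(\CC),\cW_j(m))\otimes\RR$. So Beilinson's regulator gives a map
\[ \reg:H^3_\mot(Y_K,\cW_j(m+1))\longrightarrow N_K(m-1)\otimes\RR . \]
For odd $m$, his conjecture asks for a class whose regulator in the adjoint part is $L'(1-m)$ times a non-zero rational vector.

\begin{introtheorem}\label{thm:main}
Let $f$ and $\chi$ be as above, and let $m\in\{3,5,7\}$ with $m\ge k$. Then there are a level $K$, a class $x\in H^3_\mot(Y_K,\cW_{k-2}(m+1))$ and a vector $b\in N_K(m-1)$ such that
\[ \reg(x)=L'(\ad f\otimes\chi,1-m)\cdot b . \]
The vector $b$ pairs non-trivially with a holomorphic cusp form. In particular its image in $M_K(m-1)$ is non-zero.
\end{introtheorem}

\section{The motive of the Siegel threefold}

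\subsection{Conventions}

We work with rational motives and the six operations of \cite{CD}. Let $N$ be a motive on a variety $q:X\to\operatorname{Spec}\QQ$. We say that $N$ is \emph{Tate on $X$} if $q_!N$ lies in the triangulated category generated by the $\QQ(n)$. That category is closed under direct summands. It has a bounded $t$-structure for which Betti realisation is exact, and faithful on the heart \cite[\S\S1--2]{DG}.

Being Tate is preserved by twists, shifts, cones and summands, and by pullback to a $\mathbf G_m$-torsor. If it holds on two of $X$, an open subset, and the complement, then it holds on the third. It can be checked after a finite \'etale covering.

For an abelian scheme $B$ of relative dimension $g$, let $h^i(B)$ be the $i$-th component of its relative motive, placed in degree $i$. Then $h^i(B)=\Sym^ih^1(B)$, and $h^i(B)\cong h^{2g-i}(B)$ up to twist and shift \cite{Ku,An}. For a curve $C$ we have $h^1(C)=h^1(\operatorname{Jac}C)$.

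A nowhere vanishing section $s$ of the square of a line bundle defines an \'etale double cover. We write $\cK(s)$ for the anti-invariant part of its relative motive. If $Q$ is a family of squarefree binary forms of even degree, the compactly supported direct image of $\cK(Q)$ from $\PP^1-\{Q=0\}$ is $h^1$ of the curve $y^2=Q$.

\subsection{Configuration spaces}

Let $\Conf_n$ be the space of $n$ distinct ordered points $x_i\in\PP^1$. For disjoint subsets $I,I'\subset\{1,\dots,n\}$ of even size, put
\[ \cK_{I,I'}=\cK\Big(\prod_{i\in I,\ i'\in I'}\det(x_i,x_{i'})\Big). \]
This motive is $\PGL_2$-equivariant. For $n\ge3$ we have $\Conf_n=\PGL_2\times M_{0,n}$, and it is pulled back from $M_{0,n}$.

\begin{lemma}\label{lem:two}
If $\min(|I|,|I'|)\le2$, then $\cK_{I,I'}$ is Tate on $\Conf_n$, and on $M_{0,n}$ when $n\ge3$.
\end{lemma}

\begin{proof}
The complement of a rational hyperplane arrangement has a Tate motive. This settles the case where $I$ or $I'$ is empty. If $|I'|=2$, move those two points to $0$ and $\infty$, and another point to $1$. The motive becomes $\cK(\prod_{i\in I}x_i)$. It is trivialised by the finite \'etale cover $x_i=s_i^2$ of $M_{0,n}$. This cover is the complement of the hyperplanes $s_i=0$, $s_i=\pm1$ and $s_i=\pm s_{i'}$.
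\end{proof}

\subsection{Reciprocity}\label{ss:recip}

Let $d$ be even, and view $\PP^d$ as the space of binary forms $P$ of degree $d$. For disjoint finite sets $I,J$ with $|I|$ even, put
\[ Z_d(I,J)=\{(P,x)\in\PP^d\times\Conf_{I\sqcup J}:P(x_i)\ne0\text{ for all }i\in I\sqcup J\}. \]
We give it the motive $\cK_I=\cK(\prod_{i\in I}P(x_i))$.

Fix the multiplicities of the roots of $P$. The resulting stratum has a finite \'etale cover by a configuration space. There $\cK_I$ becomes $\cK_{I,I'}$, where $I'$ is the set of roots of odd multiplicity. By Lemma \ref{lem:two},
\begin{equation}\label{eq:easy}
 \text{$\cK_I$ is Tate on each such stratum with $|I|\le2$ or $|I'|\le2$.}
\end{equation}

\begin{proposition}\label{prop:recip}
If $|I|+2|J|\le d+4$, then $\cK_I$ is Tate on $Z_d(I,J)$.
\end{proposition}

\begin{proof}
By \eqref{eq:easy} we may assume $|I|\ge4$. Removing a factor $\PGL_2$, we work over $M_{0,I\sqcup J}$, where the $x_i$ have global homogeneous coordinates. Let $Q(u)=\prod_{i\in I}\det(u,x_i)$. Let $B$ be the Jacobian of $y^2=Q$, of dimension $g=|I|/2-1$.

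The fibre of $Z_d(I,J)$ over $x$ is the $d$-th symmetric power of the curve $\PP^1-\{x_i:i\in I\sqcup J\}$. If $P$ has roots $u_1,\dots,u_d$, then
\[ \prod_{i\in I}P(x_i)=\prod_{l=1}^dQ(u_l). \]
Hence the compactly supported direct image of $\cK_I$ on $M_{0,I\sqcup J}$ is $\Sym^dR$, where $R$ is that of $\cK(Q)$ from the punctured line. There is a triangle
\[ \bigoplus_{i\in J}\cK(Q(x_i))[-1]\longrightarrow R\longrightarrow h^1(B). \]
So, up to shifts, $\Sym^dR$ is an iterated extension of the motives
\[ \cK\Big(\prod_{i\in J'}Q(x_i)\Big)\otimes h^{d-|J'|}(B),\qquad J'\subset J. \]
Up to twist and shift, the last factor is $h^r(B)$ with $r=2g-d+|J'|$. It vanishes if $r<0$, and otherwise it is a summand of $h^1(B)^{\otimes r}$. Our hypothesis gives
\[ r+|J'|=|I|-2-d+2|J'|\le2. \]

It therefore suffices to treat $\cK\big(\prod_{i\in J'}Q(x_i)\prod_{l\le r}Q(u_l)\big)$ on the space of $(x,u_1,\dots,u_r)$ with all $Q(u_l)\ne0$. Stratify this space by the coincidences among the $u_l$ and the $x_i$ for $i\in J$. Each stratum is some $M_{0,n}$, carrying $\cK_{I,I'}$ with $|I'|\le2$. Now apply Lemma \ref{lem:two}.
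\end{proof}

\begin{corollary}\label{cor:quartic}
If $|I|+2|J|\le8$, then $\cK_I$ is Tate on the part of $Z_4(I,J)$ where $P$ is squarefree.
\end{corollary}

\begin{proof}
Any other quartic has at most two roots of odd multiplicity, so \eqref{eq:easy} applies to the complement.
\end{proof}

We shall apply these results to $\cK(\prod_{l=1}^nP(x_l))$, for points $x_l$ which need not be distinct. Stratifying by coincidences gives spaces $Z_d(I,J)$, where $I$ indexes the clusters of odd size and $J$ those of even size. Thus $|I|+2|J|\le n$.

\subsection{Removing the discriminant}

Let $U_d\subset\mathbf A^{d+1}$ be the space of squarefree forms of degree $d$. Let $B_P$ be the Jacobian of $y^2=P$ over it.

\begin{proposition}\label{prop:U}
The motive $h^1(B_P)^{\otimes i}$ is Tate on $U_4$ for $i=0,2,4$. The motive $h^2(B_P)^{\otimes a}$ is Tate on $U_6$ for $a\le5$.
\end{proposition}

\begin{proof}
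The first assertion follows from Corollary \ref{cor:quartic}.

Over the space of all non-zero sextics $P$, let $R$ be the compactly supported direct image of $\cK(P)$ from $\PP^1-\{P=0\}$. Put $N=\Sym^2R$, so that $N=h^2(B_P)$ on $U_6$. The motive $N^{\otimes a}$ is a summand of $R^{\otimes2a}$. Since $2a\le10$, it is Tate on $\mathbf A^7-\{0\}$ by Proposition \ref{prop:recip}. By \eqref{eq:easy} it is also Tate on each stratum where $P$ has at most two roots of odd multiplicity.

Outside $U_6$, this leaves the multiplicities $(3,1,1,1)$ and $(2,1,1,1,1)$. On both strata the normalisation $C$ of $y^2=P$ has genus one, so $\Sym^2h^1(C)=\QQ(-1)[-2]$. On the first stratum $R=h^1(C)$, so $N$ is a constant Tate motive and we are done.

On the second stratum let $s$ be the double root and $P_0$ the remaining quartic factor. The motive $R$ is an extension of $h^1(C)$ by a Kummer motive in degree one, coming from the puncture at $s$. Taking symmetric squares gives a triangle
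\[ N\longrightarrow\QQ(-1)[-2]\longrightarrow N', \]
where $N'$ is the compactly supported direct image of $\cK(P_0(s)P_0(x))$ along the variable $x$. So it suffices to show that $N'^{\otimes i}$ is Tate for $i\le5$.

This concerns $\cK(P_0(s)^i\prod_{l\le i}P_0(x_l))$ on the space of $(P_0,s,x_1,\dots,x_i)$, with $P_0\in\PP^4$ squarefree and non-zero at all the points. Stratify by coincidences. The cluster containing $s$ contributes at most $2$ to $|I|+2|J|$, and the others contribute at most $i$ in total. As $i+2\le8$, Corollary \ref{cor:quartic} applies.
\end{proof}

\subsection{Descent to the moduli space}

\begin{theorem}\label{thm:tate}
For $a\in\{1,3,5\}$, the direct image of $\cV_a$ from $\cA_2$ to $\operatorname{Spec}\QQ$ is isomorphic to $\QQ(-r)[-3]$ for some $r$.
\end{theorem}

\begin{proof}
We first descend Proposition \ref{prop:U} to $\cA_1$ (for $d=4$) and $\cM_2$ (for $d=6$). The motives $N$ occurring there are summands of even tensor powers of $h^1$, so they are unaffected by quadratic twisting. They thus define $S_d$-equivariant motives on $M_{0,d}$. The compactly supported motive of $\cA_1$ or $\cM_2$ with coefficients in $N$ is the $S_d$-invariant part of that of $M_{0,d}$.

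Let $\widetilde U_d\to U_d$ be the cover which orders the roots. The map $q:\widetilde U_d\to M_{0,d}$ is smooth of relative dimension $4$, and has a section. So the $S_d$-equivariant trace map $q_!q^*N\to N(-4)[-8]$ is split surjective. After averaging the splitting over $S_d$, we see that a twist and shift of the motive we want is a summand of the one on $U_d$. Hence $N$ is Tate on $\cA_1$, respectively $\cM_2$.

The complement of $\cM_2$ in $\cA_2$ is $(\cA_1\times\cA_1)/S_2$. On $\cA_1\times\cA_1$, the motive $(h^2)^{\otimes a}$ is a sum of twists and shifts of $(h^1)^{\otimes i}\boxtimes(h^1)^{\otimes i}$ with $i\le5$. Odd $i$ contribute nothing, because of the automorphism $-1$. Even $i$ give Tate motives, by the K\"unneth formula. So $(h^2)^{\otimes a}$ is Tate on $\cA_2$, and hence so is $\cV_a$. By duality its ordinary direct image is also mixed Tate.

The realisation of $\cV_a$ is a twist of the local system of highest weight $(a,a)$, whose cohomology is determined in \cite[Theorem 2.1]{Pe}. For $a=1,3,5$ there are no level one elliptic cusp forms of weight $a+2$, $a+3$ or $2a+4$, and no Siegel cusp forms of weight $a+3$. The theorem then says that $H^i(\cA_2,\cV_a)$ vanishes for $i\ne3$ and has dimension one for $i=3$. A mixed Tate motive with this realisation has the stated form.
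\end{proof}

\section{The Eisenstein class and its regulator}

From now on $m\in\{3,5,7\}$ and $m\ge k$. We put $a=m-2$ and $\kappa=m+1=a+3$. Thus $\kappa$ is even and $j\le a$.

\subsection{The forms attached to a null vector}

Fix a volume form on $V$ taking the values $\pm1$ on orthonormal bases. It is rational, since $V$ has determinant $1$. For a non-zero null vector $\ell\in V_\RR$, choose a real null vector $\ell'$ with $(\ell,\ell')=1$, and put $W=\langle\ell,\ell'\rangle^\perp$. The null vectors with $(X,\ell)=1$ are
\[ X=\ell'+Z-\tfrac12(Z,Z)\ell,\qquad Z\in W_\CC . \]
They form an affine space under $(\ell^\perp/\ell)_\CC$. Its real structure and its volume form $dZ$ do not depend on $\ell'$. The domain $\cD$ is the subset where $\operatorname{Im}Z$ has negative norm.

On the whole affine space define
\[ \omega_\ell=X^a\,dZ,\qquad \eta_\ell=\int_{-1}^1\sigma^*\omega_\ell,\qquad\text{where }\ \sigma(t,Z)=\operatorname{Re}Z+it\operatorname{Im}Z . \]
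These are forms of degrees $3$ and $2$ with values in $\Sym^a_0V_\CC$. The form $\omega_\ell$ is closed, and is polynomial with real coefficients. So $\eta_\ell$ is purely imaginary, and the homotopy formula gives
\begin{equation}\label{eq:deta}
 d\eta_\ell=\omega_\ell-\bar\omega_\ell .
\end{equation}

Both constructions are $G(\RR)$-equivariant, and homogeneous of degree $-\kappa$ in $\ell$. The stabiliser of the line $\RR\ell$ acts transitively on $\cD$. Hence the invariant norms of $\omega_\ell$, $\eta_\ell$ and their covariant derivatives are constant multiples of $y_\ell^\kappa$, where $y_\ell=|(\operatorname{Im}Z,\operatorname{Im}Z)|^{1/2}$.

\subsection{Eisenstein series}

Let $\mathcal I$ be the space of locally constant functions $\varphi:G(\Af)\ell_0\to\QQ$ with $\varphi(\lambda\ell)=|\lambda|^{-\kappa}\varphi(\ell)$ for $\lambda\in\Af^\times$. It contains the spherical vector $\varphi^0(\ell)=\prod_p\|\ell\|_p^{-\kappa}$, the norms being defined by $\Lambda$. For $\varphi\in\mathcal I$, define a form on $\cD\times G(\Af)$ by
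\[ \eta_\varphi(\cdot,g)=\sum_\ell\varphi(g^{-1}\ell)\,\eta_\ell, \]
where $\ell$ runs over the rational null vectors modulo $\QQ^\times$. Define $\omega_\varphi$ in the same way. Both sums are dominated by the Siegel Eisenstein series $\sum\det(\operatorname{Im}\gamma Z)^{\kappa/2}$, which converges because $\kappa>3$. They descend to the Siegel threefolds.

\begin{proposition}\label{prop:eis}
For each $\varphi\in\mathcal I$ there is a class $z_\varphi\in H^3_\mot(-,\cV_a(\kappa))$ on a Siegel threefold, whose image in real Deligne cohomology is represented by $\frac12(2\pi i)^\kappa\eta_\varphi$. If $\varphi$ agrees with $\varphi^0$ outside $S$, the level may be taken to be $G(\ZZ_p)$ for $p\notin S$.
\end{proposition}

\begin{proof}
Let $A$ be the universal abelian surface and $n=2a+3=\dim A^a$. The group in question is a summand of $H^n_\mot(A^a,\QQ(n))$. Recall the description of the corresponding real Deligne cohomology group \cite{EV}. Its classes are given by smooth $\RR(n-1)$-valued $(n-1)$-forms, modulo exact forms, whose differential is the $\RR(n-1)$-part of a holomorphic $n$-form with logarithmic poles. Forms with values in $\cV_a$ give forms on $A^a$, by the flat real-analytic trivialisation of $A$.

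Suppose first that $\varphi=\varphi^0$. In the coordinates attached to $\ell_0$ we have $\omega_\varphi=E_\kappa(Z)X^a\,dZ$. Here $E_\kappa$ is the holomorphic Eisenstein series of weight $\kappa$, with constant term $\varphi^0(\ell_0)\in\QQ^\times$. By the Koecher principle, it defines a logarithmic $n$-form on $A^a$. By \eqref{eq:deta}, the form $\frac12(2\pi i)^\kappa\eta_\varphi$ therefore represents a Deligne class with Betti image $(2\pi i)^\kappa[\omega_\varphi]$.

Pair $\omega_\varphi$ with $\ell_0^a$, and integrate over the real $3$-torus of translations at the cusp $\ell_0$. The result is a non-zero rational multiple of the constant term. So $[\omega_\varphi]$ is a rational basis of the line $H^3(\cA_2,\cV_a)$. It lies in $F^\kappa$, while $F^{\kappa+1}=0$. Thus $r=\kappa$ in Theorem \ref{thm:tate}, and $(2\pi i)^\kappa[\omega_\varphi]$ is the realisation of a unique motivic class $z$. Since $H^2(\cA_2,\cV_a)=0$, the Deligne class of $z$ is determined by its Betti class. This proves the result for $\varphi^0$.

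The local factors of $\mathcal I$ are the degenerate principal series of $\operatorname{Sp}_4(\QQ_p)$ at $s=\kappa-\frac32$. These are irreducible for $s>\frac32$ \cite{KR}. So any $\varphi$ is a finite sum $\sum c_ig_i\varphi^0$ with $c_i\in\QQ$, and we take $z_\varphi=\sum c_ig_iz$. If $\varphi$ agrees with $\varphi^0$ outside $S$, we may choose the $g_i$ in $\prod_{p\in S}G(\QQ_p)$.
\end{proof}

\subsection{Restriction to the surface}\label{ss:restrict}

Let $\pr:\Sym^a_0V\to\Sym^j_0V'$ be the $H$-equivariant map which contracts $a-j$ times with $e$, projects to $V'$, and takes the traceless part. For null vectors $X\in V_\CC$ and $\xi\in V'_\CC$ it satisfies
\begin{equation}\label{eq:pr}
 (\pr X^a,\xi^j)=(X,e)^{a-j}(X,\xi)^j .
\end{equation}

Let $\cX$ be the hyperboloid $\{v\in V':(v,v)=-D\}$. Every null line not orthogonal to $e$ contains exactly one vector $v+e$ with $v\in\cX$. For $v\in\cX(\QQ)$ put
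\[ \theta_v=\pr\eta_{v+e}|_{\cD'} . \]
This form is closed by \eqref{eq:deta}, since a holomorphic $3$-form vanishes on a complex surface.

We use the coordinates given by $\ell=v+e$ and $\ell'=(e-v)/2D$. With $s=D\cdot(Z,Z)$, we have
\begin{equation}\label{eq:coord}
 (X,e)=\tfrac12(1-s),\qquad (X,v)=\tfrac12(1+s).
\end{equation}
So $\cD'$ is the locus $s=1$. Its points are the $Z=x+iy\nu$, where $x,\nu\in W_\RR$ and $y>0$ satisfy
\[ (\nu,\nu)=-1,\qquad (x,\nu)=0,\qquad (x,x)+y^2=1/D . \]
Let $C_v\subset\cD'$ be the locus $x=0$. It is the totally geodesic, totally real surface of negative planes containing $v$. The fibres of the nearest-point projection $q:\cD'\to C_v$ are the hemispheres on which $\nu$ is constant. We orient them by an orientation of $W_\RR$, and let $u_v$ be the integral of $\theta_v$ over a fibre.

\begin{lemma}\label{lem:ball}
The vector $u_v$ is non-zero and independent of the fibre. It is fixed by $\SO(W)$, and lies in $2\pi iD^{-1/2}\cdot\Sym^j_0V'$.
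\end{lemma}

\begin{proof}
The map $\sigma$ identifies the product of $(-1,1)$ and the hemisphere with the ball $\mathcal B$ of radius $D^{-1/2}$ in the Euclidean space $\nu^\perp\oplus i\RR\nu\subset W_\CC$. On this space $dZ$ is $\pm i$ times Lebesgue measure $\mu$, with a sign independent of $\nu$. Hence
\[ u_v=\pm i\int_{\mathcal B}\pr X^a\,d\mu . \]
The integral of a polynomial $P$ over a $3$-ball of radius $r$ is $\pi\sum_nc_nr^{3+2n}(\Delta^nP)(0)$, for universal constants $c_n\in\QQ$. Here $\Delta$ is the Laplacian of the rational quadratic space $W$. This gives every assertion except the first.

Choose $w\in W_\RR$ orthogonal to $\nu$ with $(w,w)=D$. Then $\xi=v+w$ is a null vector in $V'_\RR$. On $\mathcal B$ we have $0\le s<1$, and $(Z,w)$ is real with $|(Z,w)|\le\sqrt s$. By \eqref{eq:coord},
\[ (X,e)>0,\qquad (X,\xi)\ge\tfrac12(1-\sqrt s)^2>0 . \]
So \eqref{eq:pr} shows that $(u_v,\xi^j)\ne0$.
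\end{proof}

\subsection{Thom forms}

Call a $K$-invariant function $\Psi$ on $\cX(\Af)$ \emph{admissible} if $|\Psi(v)|$ is bounded by a multiple of $\varphi^0(v+e)$. For such $\Psi$, the sum
\[ \theta_\Psi(\cdot,h)=\sum_{v\in\cX(\QQ)}\Psi(h^{-1}v)\,\theta_v \]
converges to a closed $\cW_j$-valued form on $Y_K(\CC)$. The map $\Psi\mapsto\theta_\Psi$ commutes with Hecke operators.

If $\Psi$ has compact support, the sum involves finitely many orbits on each component of $Y_K(\CC)$. Then $\sum_v\Psi(h^{-1}v)\,C_v\otimes u_v$ defines a locally finite cycle $C(\Psi)$ on $Y_K(\CC)$, with coefficients in $\cW_j\otimes\CC$. We orient $C_v$ using the complex orientation of $\cD'$ and the orientation of the fibres. The product $C_v\otimes u_v$ is then independent of choices.

\begin{proposition}\label{prop:thom}
Let $\Psi$ have compact support. For every bounded closed $\cW_j$-valued $2$-form $\beta$ on $Y_K(\CC)$,
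\[ \int_{Y_K(\CC)}\theta_\Psi\wedge\beta=\int_{C(\Psi)}\beta . \]
If $\Psi$ is $\QQ$-valued, the class $[\theta_\Psi]$ lies in $2\pi iD^{-1/2}\cdot H^2(Y_K(\CC),\cW_j)$.
\end{proposition}

\begin{proof}
After unfolding, we must compare the integral of $\theta_v\wedge\beta$ over $\Gamma_v\backslash\cD'$ with that of $(u_v,\beta)$ over $\Gamma_v\backslash C_v$. Here $\Gamma_v$ is an arithmetic subgroup of the stabiliser of $v$, so $\Gamma_v\backslash C_v$ has finite volume.

A point of $\cD'$ is obtained from its projection to $C_v$ by a hyperbolic rotation, of some angle $\rho\ge0$, in the plane spanned by $v$ and $x$. The number $\rho$ is proportional to the distance from $C_v$, and $y=D^{-1/2}/\cosh\rho$. So $|\theta_v|=O(e^{-\kappa\rho})$. The volume density is $O(e^{2\rho})\,d\rho$. Parallel transport along the normal geodesic changes norms on $\cW_j$ by a factor of at most $e^{j\rho}$.

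Contracting along the normal geodesics gives $\beta=q^*(\beta|_{C_v})+d\gamma$. The curvature is non-positive, so the contraction does not increase lengths. Hence $q^*(\beta|_{C_v})$ and $\gamma$ both have norm $O((1+\rho)e^{j\rho})$.

Since $j+2-\kappa\le-1$, the products of $\theta_v$ with $\beta$, with $q^*(\beta|_{C_v})$ and with $\gamma$ are all integrable. In particular the unfolding is justified. Stokes' theorem for integrable forms on a complete manifold \cite{Ga} gives $\int d(\theta_v\wedge\gamma)=0$. Integrating $\theta_v\wedge q^*(\beta|_{C_v})$ along the fibres now proves the formula.

For the last assertion, take $\beta$ of compact support, and use Poincar\'e duality and Lemma \ref{lem:ball}.
\end{proof}

\section{The $L$-value}

For admissible $\Psi$, write $\lambda(\Psi)$ for the image of $[\theta_\Psi]$ in $N_K(-1)\otimes\CC$. For $p\notin S$, let $\delta_p$ be the characteristic function of $\cX(\QQ_p)\cap\Lambda'_p$. By Witt's theorem over $\ZZ_p$, this set is $K_pv_0$.

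\subsection{A non-zero cycle}

\begin{proposition}\label{prop:nonzero}
There are $S$, $K$ and a compactly supported $\QQ$-valued function $\Psi^0=\Psi_S\otimes\bigotimes_{p\notin S}\delta_p$ such that $\lambda(\Psi^0)$ pairs non-trivially with a holomorphic cusp form. This remains true after shrinking $K_S$.
\end{proposition}

\begin{proof}
Since $\ad\tau\otimes\chi$ is cuspidal, we have $L^S(1)\ne0$. So \eqref{eq:asai} has a pole at $s=1$. By Flicker's theorem \cite{Fl}, such a pole implies that the period
\[ \Phi\longmapsto\int_{\PGL_2(\QQ)\backslash\PGL_2(\mathbf A)}\Phi(g)\,dg \]
is non-zero on $\Pi$. For $D=1$ this is just the Petersson pairing.

At infinity, $\Pi$ is the product of two discrete series of weight $k$. The only $\GL_2(\RR)$-invariant functional on it, up to scalars, is the duality pairing. That pairing is non-zero on the extreme vectors of weights $(k,-k)$ and $(-k,k)$. So the period is non-zero on some $\Phi$ whose component at infinity is either one of these.

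Take the base point of $\cD'$ on $C_{v_0}$. The diagonal $\SO(2)$ fixes the corresponding negative plane pointwise. It therefore acts trivially on $X$ and on holomorphic $2$-forms at that point. It follows that one of the two weights above is the holomorphic one, and we choose $\Phi$ accordingly. Its restriction to $H(\mathbf A)$ defines a holomorphic cuspidal $2$-form $\beta$, with values in the line spanned by $X^j$. Choose $S$ and $K$ so that $K$ fixes $\Phi$. Then $\beta$ is a form on $Y_K(\CC)$ with $T_p\beta=t_p\beta$.

Let $\Psi^0$ be the characteristic function of $Kv_0$. By Witt's theorem $\cX(\QQ)=H(\QQ)v_0$. So $C(\Psi^0)$ is the image of
\[ \GL_2(\QQ)\backslash C_{v_0}\times\GL_2(\Af)/(K\cap\GL_2(\Af)), \]
with coefficient $u_{v_0}$. By Lemma \ref{lem:ball}, this coefficient is a non-zero multiple of the traceless part of $v_0^j$. Its pairing with $X^j$ is thus a non-zero multiple of $(X,v_0)^j\ne0$. Also, a non-zero form of type $(2,0)$ is non-zero on a totally real plane. Hence $\int_{C(\Psi^0)}\beta$ is a non-zero multiple of the period of $\Phi$.

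The form $\beta$ is rapidly decreasing, so it defines a compactly supported cohomology class. Since $T_p$ is self-adjoint, pairing with this class factors through $N_K$. Proposition \ref{prop:thom} now gives the result. Shrinking $K_S$, with $\Psi^0$ and $\beta$ fixed, multiplies the pairing by a degree.
\end{proof}

\subsection{The Euler product}

For $p\notin S$ and $v\in\cX(\QQ_p)$, write $\|v\|_p=p^{n(v)}$. Then $n(v)\ge0$, since $v$ has unit norm. Put
\[ \Psi_p(v)=\|v+e\|_p^{-\kappa}=p^{-\kappa n(v)} . \]

\begin{lemma}\label{lem:hecke}
With $y=p^{-\kappa}$ and $\epsilon=\chi(p)$, we have
\[ T_p\Psi_p=\big(y^{-1}+(1+\epsilon)p+p^2y\big)\Psi_p-y^{-1}(1-y)(1+\epsilon py)\,\delta_p . \]
\end{lemma}

\begin{proof}
The neighbours of $\Lambda_p'$ correspond to the $p^2+(1+\epsilon)p+1$ isotropic lines in $\Lambda_p'/p$. The neighbour attached to a line is
\[ \{u\in\Lambda_p':(u,w)\equiv0\bmod p\}+\ZZ_p\,p^{-1}w, \]
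where $w$ lifts a generator and $(w,w)\equiv0\bmod p^2$. We compute $n(v)$ with respect to each neighbour.

Suppose $n=n(v)\ge1$. Then $p^nv$ spans an isotropic line modulo $p$. That line gives $n-1$. The other $(1+\epsilon)p$ isotropic lines orthogonal to it give $n$, and the remaining $p^2$ give $n+1$. This proves the formula at $v$.

Suppose $n(v)=0$. The $p+1$ isotropic lines orthogonal to $v$ give $0$, and the other $p^2+\epsilon p$ give $1$. So $T_p\Psi_p(v)=p+1+(p^2+\epsilon p)y$, which again agrees with the formula.
\end{proof}

\begin{proposition}\label{prop:euler}
The function $\Psi=\Psi_S\otimes\bigotimes_{p\notin S}\Psi_p$ is admissible, and
\[ \lambda(\Psi)=\frac{L^S(m)}{\zeta^S(m+1)\,\zeta^S(2m)}\,\lambda(\Psi^0). \]
\end{proposition}

\begin{proof}
Admissibility is clear. Fix the factors away from one prime $p\notin S$, and apply $\lambda$ to Lemma \ref{lem:hecke}. The operator $T_p$ acts as $t_p$, and $py=p^{-m}$. We obtain
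\[ (1-\alpha_pp^{-m})(1-\alpha_p^{-1}p^{-m})\,\lambda(\Psi_p)=(1-p^{-m-1})(1+\epsilon p^{-m})\,\lambda(\delta_p). \]
Multiply both sides by $1-\epsilon p^{-m}$ and compare with \eqref{eq:euler}. This shows that replacing $\delta_p$ by $\Psi_p$ multiplies $\lambda$ by the Euler factor at $p$ of the stated quotient.

Starting from $\Psi^0$, make this replacement at more and more primes. The resulting forms converge locally uniformly to $\theta_\Psi$, by dominated convergence. Their periods over compact cycles therefore converge, and so do their cohomology classes.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Take $S$ and $\Psi_S$ from Proposition \ref{prop:nonzero}. The map $v\mapsto v+e$ identifies $\cX$ with the open subset of the projective null quadric where $(\ell,e)\ne0$. Extend $\Psi_S$ by homogeneity, and by zero outside this open subset, to a function $\varphi_S$ on null vectors. It is locally constant because $\Psi_S$ has compact support. Let $\varphi\in\mathcal I$ be the product of $\varphi_S$ with the spherical vectors outside $S$. Then $\varphi(v+e)=\Psi(v)$, and $\varphi$ vanishes on the null vectors orthogonal to $e$. So the restriction of $\pr\eta_\varphi$ to $\cD'\times H(\Af)$ is $\theta_\Psi$.

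Shrink $K_S$ until $Y_K$ maps to the Siegel threefold carrying the class $z_\varphi$ of Proposition \ref{prop:eis}. Pull back $2z_\varphi$ and apply $\pr$, to obtain
\[ x\in H^3_\mot(Y_K,\cW_j(m+1)). \]
By Propositions \ref{prop:eis} and \ref{prop:euler},
\[ \reg(x)=(2\pi i)^{m+1}\lambda(\Psi)=(2\pi i)^{m+1}\frac{L^S(m)}{\zeta^S(m+1)\zeta^S(2m)}\,\lambda(\Psi^0). \]
By Proposition \ref{prop:thom} we have $\lambda(\Psi^0)=2\pi iD^{-1/2}b_0$, with $b_0\in N_K(-1)$. Since $m+1$ and $2m$ are even, the denominator lies in $\QQ^\times\pi^{3m+1}$. The Euler factors of $L(m)$ at the primes of $S$ lie in $E^\times$. Therefore
\[ \reg(x)\in E^\times\cdot\pi^{1-3m}D^{-1/2}L(m)\cdot(2\pi i)^mb_0 . \]
By Lemma \ref{lem:fe}, this says that $\reg(x)=L'(1-m)\,b$, where $b$ is an $E^\times$-multiple of $(2\pi i)^mb_0\in N_K(m-1)$.

By Proposition \ref{prop:nonzero}, the vector $b$ pairs non-trivially with a holomorphic cusp form. Such a form has Hodge type $(k-1,1-k)$, so it annihilates the classes of type $(0,0)$ in $N_K$. Hence the image of $b$ in $M_K(m-1)$ is non-zero. \qed

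\end{document}
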